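# Rank controls the width and the Heegaard genus of a hyperbolic 3-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be an orientable hyperbolic 3-manifold of finite volume whose fundamental group is generated by $r$ elements. We prove that its Cheeger constant satisfies $h(M)\operatorname{vol}(M)\le 4\pi(2r-1)$, that an embedded ball of radius $R$ satisfies $\cosh R\le 2r$, and that the Heegaard genus of $M$ is at most $Cr^2$ for a universal constant $C$. For closed non-Haken manifolds the genus is at most $Cr$. It follows that the rank of a congruence arithmetic 3-manifold is comparable to its volume. It also follows that, for every closed hyperbolic 3-manifold group, the rank gradient depends on the chain of normal subgroups, so these groups do not have fixed price.

## 1. Introduction

All 3-manifolds are orientable, and $M$ is always connected. We write $\operatorname{rk}(M)$ for the minimal number of generators of $\pi_1M$, $g(M)$ for the Heegaard genus, and $h(M)$ for the Cheeger constant. A *residual chain* in a group $\Gamma$ is a decreasing sequence of finite-index normal subgroups $\Gamma_n$ with trivial intersection. Its *rank gradient* is $\lim \operatorname{rk}(\Gamma_n)/[\Gamma:\Gamma_n]$.

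DeBlois, Friedl and Vidussi [DFV] proved that, along the cyclic covers dual to a cohomology class, rank grows linearly exactly when Heegaard genus does. Behind their theorem lies a general question: does rank control a hyperbolic 3-manifold in the way that Heegaard genus does?

### Previous results

For closed hyperbolic $M$, Lackenby [La] proved $h(M)\operatorname{vol}(M)\le 8\pi(g(M)-1)$. Bachman, Cooper and White [BCW] proved $\cosh R\le 2g(M)$ for every embedded ball of radius $R$. Much less was known about rank.

* Li [Li] showed that $g(M)-\operatorname{rk}(M)$ can be arbitrarily large. It has been open whether $g(M)$ is bounded by any function of $\operatorname{rk}(M)$; see [Ze]. McMullen's conjecture, that rank bounds the radius of embedded balls in the convex core, has been open even for closed manifolds.
* Biringer and Souto [BS] obtained both bounds with an additional dependence on a lower bound for the injectivity radius. Zevenbergen [Ze] proved that genus equals rank for all but finitely many closed arithmetic manifolds of each rank.
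* Girão [Gi] found non-normal cofinal towers with positive rank gradient. It has been open, for any group, whether two residual chains can have different rank gradients; see [DS]. Abért and Nikolov [AN] showed that this cannot happen in a group with fixed price. A recent preprint [OA] gives a first group without fixed price, an amalgam of a free group with a direct product.

### Results

We write $|E|$ for the volume of a set $E$ and $P(E)$ for its perimeter.

**Theorem A.** *Let $M$ be a closed Riemannian 3-manifold with sectional curvature at most $-1$, and suppose $\pi_1M$ is generated by $r$ elements. For every $a>2\pi(2r-1)$ and $\varepsilon>0$ there are sets*
$$\emptyset=E_0\subset E_1\subset\dots\subset E_n=M$$
*with $P(E_i)\le a$ and $|E_{i+1}\setminus E_i|\le\varepsilon$ for all $i$.*

**Corollary B.** *Let $M$ be a finite-volume hyperbolic 3-manifold of rank $r$. Then:*

1. $h(M)\operatorname{vol}(M)\le 4\pi(2r-1)$.
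2. *Every embedded ball of radius $R$ in $M$ satisfies $\cosh R\le 2r$.*

Part 2 proves McMullen's conjecture for manifolds of finite volume.

**Corollary C.**

1. *There is a universal $c>0$ such that every congruence arithmetic hyperbolic 3-manifold satisfies $c\operatorname{vol}(M)\le\operatorname{rk}(M)\le c^{-1}\operatorname{vol}(M)$.*
2. *The fundamental group of every closed hyperbolic 3-manifold has a residual chain with positive rank gradient and a residual chain with zero rank gradient. It does not have fixed price.*

These groups have vanishing first $\ell^2$-Betti number. So the rank gradient of a residual chain need not equal that number, even for finitely presented linear groups.

**Theorem D.** *There is a universal constant $C$ such that every finite-volume hyperbolic 3-manifold satisfies*
$$g(M)\le C\operatorname{rk}(M)^2 .$$
*If $M$ is closed and contains no incompressible surface of genus at most $C\operatorname{rk}(M)$, in particular if $M$ is non-Haken, then $g(M)\le C\operatorname{rk}(M)$.*

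We do not decide whether a linear bound holds for all Haken manifolds, and we do not treat manifolds of infinite volume.

### The idea

Place a generating graph in a mean convex domain $\Omega\subset M$. The rank of $\pi_1\Omega$ may be enormous, but the subgroup carried by the graph has rank at most $r$. Since $\Omega$ is intrinsically negatively curved, the corresponding cover has a compact core whose boundary has area at most about $2\pi(2r-1)$. This core can be chosen to contain an almost shortest representative of a given relator.

We project the core to $M$, add a small ball that lets the relator get shorter, and enlarge the result to a new mean convex domain. The area bound is restored in every round, so errors do not accumulate. Eventually all relators die in $\Omega$, which forces $\Omega=M$.

Sections 2–4 prove Theorem A. Section 5 proves the corollaries, and Section 6 proves Theorem D.

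## 2. Reachable sets

Let $M$ be a closed Riemannian 3-manifold. Sets are taken modulo null sets. A *domain* is a compact smooth submanifold of codimension zero, possibly disconnected. It is *mean convex* if its boundary, possibly empty, has strictly positive mean curvature. The sign convention makes small balls mean convex.

We use the following standard facts [Ma].

* Perimeter is submodular: $P(E\cup F)+P(E\cap F)\le P(E)+P(F)$.
* Perimeter is lower semicontinuous in $L^1$, and the sets with $P\le a$ form an $L^1$-compact family.
* Let $q$ be smooth. In dimension three, an $L^1$-local minimizer of $F\mapsto P(F)-\int_Fq$ is a domain whose boundary has mean curvature $q$.

Fix $a,\varepsilon>0$. A *chain* is a finite sequence $\emptyset=E_0,E_1,\dots,E_n$ with $P(E_i)\le a$ and $|E_{i+1}\setminus E_i|\le\varepsilon$. A chain need not be nested: one step may discard any amount of volume. A set is *reachable* if it is the last term of a chain.

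The first lemma uses an argument of Bienstock and Seymour [BSe].

**Lemma 2.1.** *If $M$ is reachable, it is the last term of a nested chain.*

*Proof.* Take a chain ending at $M$. Consider all chains of the same length, ending at $M$, whose terms lie in the finite Boolean algebra generated by its terms. Choose one minimizing $\sum P(E_i)$ and, subject to that, $\sum|E_i|$.

Let $2\le j\le n-1$. If $P(E_{j-1}\cup E_j)<P(E_j)$, replacing $E_j$ by this union gives a better chain. Hence submodularity gives $P(E_{j-1}\cap E_j)\le P(E_{j-1})$. Replacing $E_{j-1}$ by this intersection therefore gives a chain, and minimality forces $E_{j-1}\subset E_j$. The inclusions for $j=1$ and $j=n$ are trivial. ∎

**Lemma 2.2.** *Every reachable domain $E$ with $P(E)<a$ is contained in a reachable mean convex domain.*

*Proof.* Extend the outward unit normal of $\partial E$ to a smooth vector field $V$ on $M$ with $|V|\le1$. Choose a smooth function $q>0$ with
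$$q\ge\operatorname{div}V\ \text{ on }E,\qquad \int_{M\setminus E}q<a-P(E).$$
Put $J(F)=P(F)-\int_Fq$. The second condition gives
$$F\supset E\ \text{ and }\ J(F)\le J(E)\quad\Longrightarrow\quad P(F)<a. \tag{1}$$
By the divergence theorem, $P(E)=\int_E\operatorname{div}V$ and $P(E\cap F)\ge\int_{E\cap F}\operatorname{div}V$. Submodularity gives $P(F\cup E)\le P(F)+\int_{E\setminus F}\operatorname{div}V$, and so
$$J(F\cup E)\le J(F)\quad\text{for every }F. \tag{2}$$

An $L^1$-limit $F$ of reachable sets $F_k$ is reachable, because $P(F)\le a$ and $|F\setminus F_k|\le\varepsilon$ for large $k$. Thus $J$ has a minimizer $\Omega$ among the reachable sets containing $E$.

Suppose $|F\triangle\Omega|\le\varepsilon$ and $J(F)<J(\Omega)$. By (2) and (1), the set $F\cup E$ satisfies $J(F\cup E)<J(\Omega)$ and $P(F\cup E)<a$. Also $|(F\cup E)\setminus\Omega|\le\varepsilon$, so it is reachable. This contradicts the choice of $\Omega$.

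Hence $\Omega$ is an unconstrained local minimizer of $J$. It is therefore a domain whose boundary has mean curvature $q>0$. ∎

## 3. Cores with small boundary

We write $K$ for sectional curvature.

**Proposition 3.1.** *Let $\Omega$ be a compact connected Riemannian 3-manifold with $K\le-1$ and nonempty boundary of positive mean curvature. Let $Y\to\Omega$ be a connected cover with $\pi_1Y$ generated by $r$ elements. Let $c$ be a rectifiable essential loop in $Y$, and let $\sigma>0$. Then there is a connected domain $N\subset\operatorname{int}Y$ such that:*

1. *$\pi_1N\to\pi_1Y$ is an isomorphism;*
2. $\operatorname{area}(\partial N)<2\pi(2r-1)+\sigma$;
3. *$N$ contains a loop freely homotopic to $c$ of length less than $\operatorname{length}(c)+\sigma$.*

The proof uses the shrinkwrapping method of Calegari and Gabai [CG], in the $\mathrm{CAT}(-1)$ form due to Soma [So]. We first adjust the metric.

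### 3.1. Two changes of metric

The next lemma is a smooth version, for mean convex boundary, of the curvature bound of Alexander, Berg and Bishop [ABB].

**Lemma 3.2.** *Let $\Omega$ be as in Proposition 3.1 and let $\lambda>1$. There is a metric on $\Omega$, $\lambda$-bi-Lipschitz to the given one, with $K<-1$ and strictly convex boundary.*

*Proof.* Let $\rho=-\operatorname{dist}(\cdot,\partial\Omega)$. On a collar of the boundary, $\rho$ is smooth, $\Delta\rho>0$, and $\|\operatorname{Hess}\rho\|\le\Lambda$ for some $\Lambda>0$. Let $\tau>0$ be smaller than both $1/\Lambda$ and the width of the collar. Put $\psi(s)=\int_0^se^{-1/t}\,dt$ for $s>0$ and $\psi(s)=0$ otherwise, and define
$$u=3\Lambda\tau\,\psi(1+\rho/\tau).$$
As a function of $\rho\le 0$, it satisfies
$$0\le u\le3\Lambda\tau,\qquad u''\ge\Lambda u'\ge0,\qquad u'(0)>\Lambda .$$

Let $\Pi$ be a tangent plane at a point of the collar, with unit normal $\nu$, and put $s^2=1-\langle\nu,\nabla\rho\rangle^2$. Since $\nabla\rho$ lies in the kernel of $\operatorname{Hess}\rho$, we have $|\operatorname{Hess}\rho(\nu,\nu)|\le\Lambda s^2$. Hence
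$$\operatorname{tr}_\Pi\operatorname{Hess}u=u'\bigl(\Delta\rho-\operatorname{Hess}\rho(\nu,\nu)\bigr)+u''s^2\ge0 .$$
Multiply the metric by $e^{2u}$. The curvature of $\Pi$ becomes
$$e^{-2u}\bigl(K(\Pi)-\operatorname{tr}_\Pi\operatorname{Hess}u-\langle\nabla u,\nu\rangle^2\bigr)\le-e^{-6\Lambda\tau}.$$
The principal curvatures $k_i$ of the boundary become $e^{-u}(k_i+u'(0))>0$. Take $\tau$ small and rescale by a constant close to $1$. ∎

In the new metric the universal cover of $\Omega$ is $\mathrm{CAT}(-1)$, and its interior is diffeomorphic to $\mathbb R^3$. Thus $\Omega$ and its covers are aspherical and irreducible, and $\pi_1\Omega$ is torsion-free and contains no $\mathbb Z^2$. Every essential loop in a cover is homotopic to a closed geodesic in the interior.

The first step in the next proof is a standard perturbation; compare [Ca].

**Lemma 3.3.** *Let $Y$ be a Riemannian 3-manifold with $\sup K<-1$. Let $\gamma_0\subset\operatorname{int}Y$ be a closed geodesic that is not a multiple cover, and let $\lambda>1$. One can change the metric on a compact subset of $\operatorname{int}Y$, by a bi-Lipschitz factor at most $\lambda$, so that $K\le-1$ and $\gamma_0$ is homotopic to a simple closed geodesic $\gamma$ with a neighborhood of constant curvature.*

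*Proof.* The curve $\gamma_0$ has finitely many multiple points. Around each, choose a small ball $B$ that meets $\gamma_0$ in distinct diameters. Inside $\frac12B$, replace these by nearby pairwise disjoint geodesic segments, and interpolate in $B\setminus\frac12B$.

The resulting simple curve $\gamma$ is $C^\infty$-close to $\gamma_0$. Its curvature vector is $C^\infty$-small and is supported where distinct strands are a definite distance apart. So there is a $C^\infty$-small compactly supported function $u$, vanishing on $\gamma$, whose gradient along $\gamma$ is that curvature vector. Multiplying the metric by $e^{2u}$ makes $\gamma$ a geodesic. The new metric $\mathsf g$ has $K\le-\kappa^2$ for some $\kappa>1$.

In cylindrical Fermi coordinates about $\gamma$, consider the metric of constant curvature $-\kappa^2$
$$\mathsf g_0=d\rho^2+\kappa^{-2}\sinh^2(\kappa\rho)\,d\theta^2+\cosh^2(\kappa\rho)\,dz^2. \tag{3}$$
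It is rotationally symmetric, hence well defined around all of $\gamma$. The smooth tensor $\mathsf g_0-\mathsf g$ and its first derivatives vanish along $\gamma$.

Let $\beta$ be a fixed cutoff function of $\log\rho/\log\delta$, with values in $[0,1]$, equal to $1$ for $\rho\le\delta^2$ and to $0$ for $\rho\ge\delta$. Then
$$\rho|\nabla\beta|+\rho^2|\nabla^2\beta|=O(1/|\log\delta|).$$
As $\delta\to0$, the metric $\mathsf g+\beta(\mathsf g_0-\mathsf g)$ therefore tends to $\mathsf g$ in $C^1$, and its curvature tensor is $(1-\beta)R_{\mathsf g}+\beta R_{\mathsf g_0}+o(1)$. For small $\delta$ it has the required properties. ∎

### 3.2. Wrapping

The area of a Lipschitz map is counted with multiplicity.

**Lemma 3.4.** *Let $Y$ be a metrically complete Riemannian 3-manifold with strictly convex boundary and $K\le-1$. Let $\gamma\subset\operatorname{int}Y$ be a simple closed geodesic with a neighborhood of constant curvature. Every map to $Y\setminus\gamma$ from a closed connected orientable surface of genus $n\ge1$ is homotopic in $Y\setminus\gamma$ to a Lipschitz map of area less than $2\pi(2n-1)$.*

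*Proof.* Since $Y$ is irreducible and $\gamma$ is essential, $Y\setminus\gamma$ is irreducible, so $\pi_2(Y\setminus\gamma)=0$. A small torus around $\gamma$ is incompressible in $Y\setminus\gamma$. Indeed, a compressing curve would have to be a meridian, and would give a sphere meeting $\gamma$ once.

Let $X$ be the universal cover of $Y\setminus\gamma$, and $\bar X$ its metric completion. Then $\bar X\setminus X$ is a union of uniformly separated lines, which we call *axes*. Each axis has a neighborhood with the metric (3), where now $\theta,z\in\mathbb R$.

Such a neighborhood is a chain of convex wedges glued along convex faces, so it is $\mathrm{CAT}(-1)$ by Reshetnyak's gluing theorem. Thus $\bar X$ is complete, simply connected and locally $\mathrm{CAT}(-1)$. By the Cartan–Hadamard theorem it is $\mathrm{CAT}(-1)$. See [AKP] for these theorems.

*Pushing off the axes.* Let $f$ be a Lipschitz map from an interval or a disk $D$ to $\bar X$, with $f(\partial D)\subset X$. Choose a small $\delta$ so that the closed $\delta$-tubes about the axes miss $f(\partial D)$. Only finitely many tubes meet $f(D)$. Treat each as follows.

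Choose $\Theta>0$ bounding $|\theta|$ on the compact set $f(D)\cap\{\rho=\delta\}$. Inside the tube, compose $f$ with the 1-Lipschitz map that truncates $\theta$ to $[-\Theta,\Theta]$. Call the result $f'$.

The wedge $W=\{\rho\le\delta,\ |\theta|\le\Theta\}$ is bi-Lipschitz to the product of a half-disk with $\mathbb R$. So for small $t>0$ there is a map $W\to W\cap X$ that preserves $z$, sends $\{\rho\le t\}$ into itself, is the identity on $\{\rho\ge t\}$, and has Lipschitz constant bounded independently of $t$. Composing $f'$ with these maps gives $f_t\colon D\to X$.

If $D$ is a disk, then $\operatorname{area}f'\le\operatorname{area}f$, and $\operatorname{area}f_t\to\operatorname{area}f'$ as $t\to0$. For the latter, both Jacobians vanish almost everywhere on the $f'$-preimage of the axes, and the measure of $\{0<\rho\circ f'<t\}$ tends to zero.

If $D$ is an interval, the geodesic homotopies from $f$ to $f'$ and from $f'$ to $f_t$ have areas $O(\delta)$ and $O(t)$. Only the second constant depends on $\Theta$. Both areas are as small as we like if we choose first $\delta$ and then $t$ small.

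*Straightening the surface.* Give the surface a cell structure with one vertex, $2n$ edges and one face. Lift the face to $X$, and replace its $4n$ sides by geodesics of $\bar X$. By Reshetnyak's majorization theorem [AKP], this closed curve is spanned by a 1-Lipschitz map from a convex hyperbolic polygon with at most $4n$ sides. Its area is strictly less than $(4n-2)\pi$.

Push the sides into $X$, treating paired sides equivariantly. The new closed curve still bounds a Lipschitz disk in $\bar X$ of area less than $(4n-2)\pi$. Push this disk into $X$, keeping the strict inequality.

The result descends to a map from the surface to $Y\setminus\gamma$ that induces the original homomorphism on $\pi_1$. Since $\pi_2(Y\setminus\gamma)=0$, it is homotopic to the original map. ∎

To obtain embedded surfaces we use the following known result.

**Theorem 3.5** (Freedman–Hass–Scott [FHS], Waldhausen [Wa]). *Let $Z$ be a compact irreducible Riemannian 3-manifold. Let $S\subset\operatorname{int}Z$ be a closed orientable surface whose components are $\pi_1$-injective and are not spheres. If its inclusion is homotopic to a Lipschitz map into $\operatorname{int}Z$ of area less than $b$, then $S$ is ambient isotopic in $\operatorname{int}Z$ to a surface of area less than $b$.*

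To obtain this formulation, enlarge the metric near $\partial Z$, away from the given map, to make the boundary convex. By [FHS, §§5–7], the least area representative of each component is an embedding or a double cover of an embedded one-sided surface, and any two have disjoint or equal images. A small perturbation gives disjoint embeddings. Their union is isotopic to $S$ by [Wa]. Returning to the original metric does not increase area.

### 3.3. Proof of Proposition 3.1

Apply Lemma 3.2 to $\Omega$ and lift the metric to $Y$. Apply Lemma 3.3 to the primitive closed geodesic underlying $c$. Now $c$ is homotopic to a multiple of a simple closed geodesic $\gamma$, and this multiple is shortest in its free homotopy class.

The bi-Lipschitz constants can be taken arbitrarily close to $1$. So it suffices to find $N\supset\gamma$ satisfying condition 1, with $\operatorname{area}(\partial N)<2\pi(2r-1)$ in the new metric.

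By Thurston's hyperbolization theorem for Haken manifolds, $\operatorname{int}\Omega$ admits a complete hyperbolic metric. By the tameness theorem [Ag1, CG], $\operatorname{int}Y$ is therefore the interior of a compact manifold. Choose a domain $N_1$, with $\gamma$ in its interior, such that
$$\operatorname{int}Y\setminus\operatorname{int}N_1\cong\partial N_1\times[0,\infty).$$
By Poincaré–Lefschetz duality, the genera of the components of $\partial N_1$ sum to at most $b_1(N_1)\le r$.

Cut $N_1$ along compressing disks disjoint from $\gamma$ for as long as possible. This expresses $N_1$ as a domain $N_0\supset\gamma$, with no ball components, together with some balls and 1-handles. Put $S=\partial N_0$.

The surface $S$ is nonempty and has no sphere components. Its genera $n_j$ satisfy $\sum n_j\le r$. Each component is $\pi_1$-injective in $N_0\setminus\gamma$ by the loop theorem. It is also $\pi_1$-injective in $Y\setminus\gamma$, since attaching balls, 1-handles and collars preserves this property.

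By Lemma 3.4, $S$ is homotopic in $Y\setminus\gamma$ to a map of area less than
$$\sum_j2\pi(2n_j-1)\le2\pi(2r-1).$$
Push this map and the homotopy slightly off $\partial Y$. They then lie in a compact irreducible manifold $Z$, obtained from $N_1$ by adding a long collar and deleting a thin tube about $\gamma$. By Theorem 3.5, an ambient isotopy fixing $\gamma$ makes the area of $S$ less than $2\pi(2r-1)$.

Apply this isotopy to $N_1$. Then shrink the balls and thin the 1-handles until their contribution to the boundary area is negligible, and smooth the corners. The resulting domain $N$ contains $\gamma$, and its inclusion into $Y$ is a homotopy equivalence. ∎

## 4. Proof of Theorem A

Fix $a>2\pi(2r-1)$ and $\varepsilon>0$. By Lemma 2.1 it suffices to show that $M$ is reachable. Suppose it is not.

Let $G$ be a wedge of $r$ circles, and let $f_0\colon G\to M$ be a piecewise smooth $\pi_1$-surjective embedding. A *state* is a pair $(\Omega,f)$, where $\Omega$ is a reachable mean convex domain and $f\colon G\to\Omega$ is homotopic in $M$ to $f_0$. Since $\Omega\ne M$, each component of $\Omega$ has nonempty boundary. We write $\ker f_*$ for the kernel of $\pi_1G\to\pi_1\Omega$.

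A thin neighborhood of $f_0(G)$ is reachable in one step and has perimeter less than $a$. So states exist by Lemma 2.2.

**Claim.** *Let $(\Omega,f)$ be a state, and let $w\in\pi_1G$ be trivial in $\pi_1M$. Then there is a state $(\Omega',f')$ such that $\ker f'_*$ contains both $\ker f_*$ and $w$.*

*Proof.* Choose $\delta>0$ so that every closed $\delta$-ball in $M$ is embedded and convex, has volume less than $\varepsilon$, and has boundary area less than $\frac12(a-2\pi(2r-1))$. Let $c$ be a rectifiable loop freely homotopic to $f(w)$ in $\Omega$, and fix $L=\operatorname{length}(c)+1$.

There is $\eta\in(0,1)$ with the following property:

> Every null-homotopic loop in $M$ of length between $2\delta$ and $L$ has a subarc of length $\delta$ whose endpoints are at distance at most $\delta-\eta$.

Otherwise, by the Arzelà–Ascoli theorem, a sequence of such loops would converge to a nonconstant null-homotopic closed geodesic. None exists in negative curvature.

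Suppose $w\notin\ker f_*$. Let $p\colon Y\to\Omega$ be the cover of the component containing $f(G)$ that corresponds to $f_*(\pi_1G)$. The map $f$, the loop $c$, and the homotopy between $c$ and $f(w)$ all lift to $Y$.

Proposition 3.1 gives a domain $N\subset\operatorname{int}Y$ with
$$\operatorname{area}(\partial N)<\tfrac12\bigl(a+2\pi(2r-1)\bigr),$$
and a loop $c_1\subset N$, homotopic to the lift of $c$, of length at most $\operatorname{length}(c)+\eta/2$. Homotope the lift of $f$ to a map $f_1\colon G\to N$. Since $\pi_1N\to\pi_1Y$ is an isomorphism, the kernel of $\pi_1G\to\pi_1N$ is $\ker f_*$, and $c_1$ is freely homotopic to $f_1(w)$ in $N$.

The loop $p(c_1)$ is null-homotopic in $M$. If its length is at most $2\delta$, let $B$ be a $\delta$-ball containing it. Otherwise, let $B$ be a $\delta$-ball containing a subarc as above. In the first case $p(c_1)$ contracts in $B$. In the second case a homotopy of that subarc inside $B$ shortens it by at least $\eta$.

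We next enclose $p(N)\cup B$ in a reachable domain. Choose a smooth function $\beta\colon Y\to[0,1]$, compactly supported in $\operatorname{int}Y$ and equal to $1$ on $N$, with $\int|\nabla\beta|$ close to $\operatorname{area}(\partial N)$. Choose a similar function $\beta_B$ on $M$ for $B$, with support of volume less than $\varepsilon$. The function
$$\zeta(x)=\beta_B(x)+\sum_{y\in p^{-1}(x)}\beta(y)$$
is smooth on $M$, is at least $1$ on $p(N)\cup B$, and satisfies $\int|\nabla\zeta|<a$.

By the coarea formula and Sard's theorem, some $E=\{\zeta\ge t\}$ with $0<t<1$ is a domain with $P(E)<a$. Since $E\setminus\Omega\subset\operatorname{supp}\beta_B$, it is reachable. By Lemma 2.2 it lies in a reachable mean convex domain $\Omega'$.

Put $f'=p\circ f_1$. Then $(\Omega',f')$ is a state and $\ker f'_*\supset\ker f_*$. Either $w\in\ker f'_*$, or $f'(w)$ is freely homotopic in $\Omega'$ to a loop of length at most $\operatorname{length}(c)-\eta/2$. In the latter case, repeat the construction with this loop and the same $\delta$, $L$ and $\eta$. The process ends after finitely many rounds. ∎

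The kernel of $\pi_1G\to\pi_1M$ is normally generated by finitely many elements. Applying the Claim to each in turn, we obtain a state $(\Omega,f)$ in which all of them die. Let $\Omega_0$ be the component containing $f(G)$. Then the identity of $\pi_1M$ factors through $\pi_1\Omega_0$.

By Lemma 3.2, $\Omega_0$ is aspherical. It has nonempty boundary, so $H_3(\pi_1\Omega_0;\mathbb Z)=0$. But $H_3(\pi_1M;\mathbb Z)=\mathbb Z$. This contradiction proves Theorem A. ∎

## 5. Proofs of the corollaries

**Proof of Corollary B.** We first show that for every open set $U\subset M$ there is a set $E$ with
$$|E\cap U|=\tfrac12|U|,\qquad P(E)\le2\pi(2r-1). \tag{4}$$
If $M$ is closed, some term of the sequence in Theorem A bisects $U$ up to an error $\varepsilon$. Let $\varepsilon\to0$ and $a\to2\pi(2r-1)$, and take an $L^1$-limit.

If $M$ has cusps, Thurston's Dehn filling theorem gives closed hyperbolic fillings $M_k$, together with embeddings $\phi_k\colon C_k\to M_k$ of a compact exhaustion of $M$, with bi-Lipschitz constants tending to $1$. Each $M_k$ has rank at most $r$. Apply (4) to $\phi_k(U\cap\operatorname{int}C_k)$, pull back to $M$, and take a local $L^1$-limit. Since $M$ has finite volume, the limit satisfies (4).

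Taking $U=M$ proves part 1. For part 2, take $U$ to be the ball. A set bisecting a hyperbolic ball has at least as much perimeter inside the ball as an equatorial disk has area [BCW]. Hence $2\pi(\cosh R-1)\le2\pi(2r-1)$. ∎

**Proof of Corollary C.** (1) Congruence arithmetic hyperbolic 3-manifolds have spectral gap at least $3/4$, by the work of Gelbart–Jacquet and Jacquet–Langlands; see [BuS]. Buser's inequality, which also holds in finite volume [DM], then gives a universal lower bound for $h(M)$. Now apply Corollary B. The linear upper bound on rank is a standard consequence of the Jørgensen–Thurston theorem [KR].

(2) Let $\Gamma=\pi_1M$. We construct an expanding chain as in [LLR]. Embed $\Gamma$ as a Zariski dense subgroup of $\mathrm{SL}_2$ over a number field. Restriction of scalars embeds it in some $\mathrm{GL}_d(\mathbb Z[1/q])$, and the identity component of its Zariski closure is semisimple.

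By Salehi Golsefidy and Varjú [SV], the Cayley graphs of its reductions modulo squarefree integers prime to $q$ form an expander family. Let $p_1,p_2,\dots$ be distinct primes not dividing $q$, and let $\Gamma_n$ be the kernel of reduction modulo $p_1\cdots p_n$. This is a residual chain. The corresponding covers of $M$ have Cheeger constants bounded away from zero [Lu, Chapter 4]. By Corollary B, the rank gradient is positive.

A chain with zero gradient comes from virtual fibering, as in [AN]. By [Ag2], some finite-index normal subgroup $\Gamma'$ has an epimorphism $\phi\colon\Gamma'\to\mathbb Z$ with finitely generated kernel. For fixed $n$, the groups $\Gamma_n\cap\phi^{-1}(m\mathbb Z)$ have bounded rank [DFV, Lemma 2.3], while their indices tend to infinity with $m$. Choose $m_1\mid m_2\mid\cdots$ so that the ratio of rank to index is less than $1/n$ for $m=m_n$. The groups
$$\Delta_n=\Gamma_n\cap\ker\bigl(\Gamma'\to H_1(\Gamma';\mathbb Z/m_n)\bigr)$$
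form a residual chain in $\Gamma$. By Schreier's inequality, $\operatorname{rk}(\Delta_n)/[\Gamma:\Delta_n]<1/n$.

The profinite action associated with a residual chain is free, and its cost is one plus the rank gradient [AN]. So $\Gamma$ has free probability-measure-preserving actions of different costs. ∎

## 6. Heegaard genus

Until the last paragraph of this section, $M$ is a closed hyperbolic manifold of rank $r$, and $\Gamma=\pi_1M$. All implied constants are universal. The *total genus* of a closed orientable surface is the sum of the genera of its components.

### 6.1. From area to handles

**Lemma 6.1.** *$M$ has a handle decomposition in which the boundary at every stage has total genus $O(r)$.*

A related comparison between area and handle width appears in [HM].

*Proof.* We use the Jørgensen–Thurston triangulation, as constructed by Kobayashi and Rieck [KR]. They take a neighborhood $X$ of the thick part and a uniformly separated net in $X$, and divide the part of each Voronoi cell lying in $X$ into boundedly many tetrahedra. After subdividing, we get a simplicial triangulation of $X$ and universal constants $\mu\in(0,1)$ and $D$ such that:

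* $M\setminus\operatorname{int}X$ is a disjoint union of solid tori;
* the ball $B(x,\mu)\subset M$ is embedded for every $x\in X$;
* every ball of radius $1$ meets at most $D$ tetrahedra.

Apply Theorem A with $a=4\pi r$ and with $\varepsilon$ one sixth of the volume of a $\mu$-ball. For $x\in X$, let $d_i(x)$ be the fraction of $B(x,\mu)$ occupied by $E_i$. It is continuous in $x$. As $i$ grows, it increases from $0$ to $1$ in steps of at most $1/6$. Order the vertices $v_1,v_2,\dots$ by the first index $i$ at which $d_i(v)\ge1/2$.

Fix $k$, and let $i$ be that index for $v_k$. Then $d_i\ge1/2$ at $v_1,\dots,v_k$, and $d_i\le2/3$ at all other vertices. Call an edge *cut* if it joins these two classes. Each cut edge contains a point $x$ with $1/2\le d_i(x)\le2/3$.

By the relative isoperimetric inequality, the perimeter of $E_i$ inside $B(x,\mu)$ is at least a universal positive constant. These balls, one for each cut edge, have bounded overlap. So there are $O(r)$ cut edges.

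Let $L_k$ be the full subcomplex on $v_1,\dots,v_k$, together with every complementary solid torus whose whole boundary lies in that subcomplex. Let $M_k$ be a regular neighborhood of $L_k$ in $M$. Up to homeomorphism, $\partial M_k$ consists of two parts:

* the normal surface in $X$ separating the two classes of vertices, which has one disk in each tetrahedron containing a cut edge;
* subsurfaces of those tori of $\partial X$ that this normal surface meets.

The normal surface has $O(r)$ disks and $O(r)$ boundary curves. Hence $\partial M_k$ has $O(r)$ components and Euler characteristic of size $O(r)$. Its total genus is therefore $O(r)$.

Passing from $L_k$ to $L_{k+1}$ adds boundedly many simplices and at most one solid torus. So $M_{k+1}$ is obtained from $M_k$ by boundedly many handles. Each handle changes the total genus of the boundary by at most one. ∎

We now use thin position, due to Scharlemann and Thompson [ST]. They measure a level surface by $\sum(2\operatorname{genus}-1)$, summed over its non-spherical components. A thin decomposition minimizes, in particular, the largest of these numbers. In an irreducible manifold, its thin levels are incompressible and have no sphere components.

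By Lemma 6.1, a thin decomposition therefore has the form
$$M=A_1\cup_{F_1}A_2\cup_{F_2}\cdots\cup_{F_{n-1}}A_n. \tag{5}$$
Here each $F_i$ is a nonempty closed incompressible surface of total genus $O(r)$. Each *slab* $A_i$, possibly disconnected, has a Heegaard surface of total genus $O(r)$ separating $F_{i-1}$ from $F_i$.

If $M$ has no incompressible surface of genus at most $Cr$, for a suitable universal $C$, then $n=1$. This proves the second assertion of Theorem D.

For the first assertion we group the slabs into $O(r)$ blocks, each built from $O(r)$ handles.

### 6.2. Rigid submanifolds

For a compact manifold $Q$, let $m(Q)$ be the least total number of handles needed to build $Q$ from the empty set. Then $g(M)\le m(M)$. If $Q'$ is obtained by cutting $Q$ along a properly embedded two-sided surface $\Sigma$, then
$$m(Q)\le m(Q')+m(\Sigma), \tag{6}$$
because each $j$-handle of $\Sigma$ gives a $(j+1)$-handle in the regluing. The slabs and surfaces in (5) satisfy $m(A_i)=O(r)$ and $m(F_i)=O(r)$.

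Call a compact connected 3-dimensional submanifold $Q\subset M$ *admissible* if it is irreducible, has nonempty boundary, and its fundamental group is nontrivial and injects into $\Gamma$. Such a $Q$ has no sphere boundary components, so $\chi(Q)\le0$.

Call an admissible $Q$ *rigid* if its boundary is incompressible and no noncyclic subgroup of $\pi_1Q$ preserves two distinct boundary components of the universal cover $\widetilde Q$.

**Lemma 6.2.** *If an admissible $Q$ contains no rigid submanifold, then $m(Q)\le2+20|\chi(Q)|$.*

*Proof.* Induct on $|\chi(Q)|$. If $\chi(Q)=0$, the boundary consists of tori. These compress, since $\Gamma$ contains no $\mathbb Z^2$. So $Q$ is a solid torus and $m(Q)=2$.

Suppose $\chi(Q)<0$ and $\partial Q$ is compressible. Cutting along an essential disk gives at most two admissible pieces and lowers the total $|\chi|$ by one. By (6),
$$m(Q)\le1+4+20(|\chi(Q)|-1).$$

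Finally, suppose $\partial Q$ is incompressible. Since $Q$ is not rigid, a noncyclic subgroup preserves two boundary planes of $\widetilde Q$. It lies in a surface group, so it contains a free group of rank two. For a pair of pants $\Sigma_0$, this gives a $\pi_1$-injective map
$$(\Sigma_0\times I,\ \Sigma_0\times\partial I)\to(Q,\partial Q)$$
that is not homotopic, as a map of pairs, into $\partial Q$.

By the enclosing theorem of Jaco–Shalen and Johannson [JS], this map is homotopic into the characteristic submanifold of $Q$. Its Seifert components are solid tori. Hence some component $J$ is an $I$-bundle over a compact connected surface $\Sigma$ with $k:=-\chi(\Sigma)\ge1$.

The frontier of $J$ consists of $b\le k+2\le3k$ incompressible annuli, and $m(J)\le k+4\le5k$. The closure of $Q\setminus J$ has at most $b$ components. They are admissible, and their total $|\chi|$ is $|\chi(Q)|-k$. By (6) and induction,
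$$m(Q)\le5k+2b+\bigl(2b+20(|\chi(Q)|-k)\bigr)\le20|\chi(Q)|.\qquad∎$$

The next lemma plays the role that acylindrical accessibility plays in [DFV]. Its proof follows the method of weighted Stallings folds; see Weidmann [We] and Hill [Hi].

**Lemma 6.3.** *$M$ contains at most $4r-3$ pairwise disjoint rigid submanifolds.*

*Proof.* Let $Q_1,\dots,Q_s$ be disjoint and rigid, with $s\ge 1$. Their boundaries are incompressible surfaces in $M$ of genus at least two. Let $T$ be the Bass–Serre tree of the resulting splitting of $\Gamma$. Color a vertex black if it corresponds to some $Q_j$, and white otherwise. Every edge joins a black vertex to a white vertex.

At a black vertex $v$, corresponding to $Q$, the following hold.

(a) No noncyclic group fixes two edges at $v$.

(b) The stabilizer $\Gamma_v$ fixes no edge at $v$.

(c) If $c\ne1$ fixes an edge at $v$, and a nontrivial power of $c$ fixes another edge at $v$, then $c$ fixes both.

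Property (a) is the definition of rigidity. If (b) failed, a boundary component of $Q$ would carry all of $\pi_1Q$. Then $Q$ would be a product [He, Chapter 10], contradicting (a).

For (c), the two boundary planes project to distinct boundary annuli of $\widetilde Q/\langle c\rangle$. Their core curves represent $c$ and $c^j$, where $j\ge1$ is least such that $c^j$ fixes the second edge. By the relative core theorem [Mc], both curves lie on the boundary of a compact core, which we may take to be a solid torus. Disjoint essential simple curves on a torus are parallel, so $j=1$.

*Weights.* For $A\le\Gamma$, put
$$\omega(A)=\begin{cases}4&A\text{ trivial},\\ 2&A\text{ infinite cyclic},\\ 1&A\text{ noncyclic}.\end{cases}$$
For a vertex $v$ of $T$ and $A\le\Gamma_v$, put $\omega_v(A)=\omega(A)-1$ if $v$ is black and $A$ fixes no edge at $v$. Otherwise put $\omega_v(A)=\omega(A)$. We claim that
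$$\omega_v(A)+\omega_v(B)\le\omega(E)+\omega_v(\langle A,B\rangle)\qquad\text{whenever }A,B\le\Gamma_v,\ E\le A\cap B. \tag{7}$$

First consider the inequality with $\omega$ in place of $\omega_v$. If both $\omega(A)$ and $\omega(B)$ are less than $\omega(E)$, their sum is at most $\omega(E)$. If, say, $\omega(A)=\omega(E)$, then $\omega(\langle A,B\rangle)=\omega(B)$. Here we use that centralizers of nontrivial elements of $\Gamma$ are cyclic.

This implies (7), except when $v$ is black and $A$ and $B$ each fix an edge at $v$ but fix no common edge there. In that case $A$ and $B$ are nontrivial, and $E$ is trivial or infinite cyclic by (a). If $E$ is infinite cyclic, (c) shows that $A$ and $B$ are both noncyclic. Either way $\omega(A)+\omega(B)\le\omega(E)$, which proves (7).

*Folding.* Consider connected $\Gamma$-graphs $\mathcal G$ with finitely many orbits and finitely generated stabilizers, equipped with an equivariant surjective graph morphism $\pi\colon\mathcal G\to T$. Define
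$$\Phi(\mathcal G)=\sum_{\text{edge orbits}}\omega(\Gamma_e)-\sum_{\text{vertex orbits}}\omega_{\pi(v)}(\Gamma_v).$$

Start with the Cayley graph of $\Gamma$ on $r$ generators. Map its edges equivariantly to nonconstant edge paths in $T$, allowing backtracking, so that every edge orbit of $T$ is covered. Subdividing gives a graph $\mathcal G_0$ as above. The action is free, so $\Phi(\mathcal G_0)=4(r-1)$.

A *fold* equivariantly identifies two edges $e_1,e_2$ that share a vertex and have the same image in $T$.

Finitely many folds turn $\mathcal G_0$ into $T$. Indeed, there are finitely many orbits and the stabilizers in $T$ are finitely generated, so $T$ is obtained by finitely many equivariant identifications of pairs of vertices or edges. Two vertices with the same image are joined by a path whose image backtracks, and successive folds shorten this path until they are identified. Two edges with the same image are identified by one more fold after identifying a pair of endpoints.

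We check that a fold does not increase $\Phi$. Let $v_1,v_2$ be the other endpoints of $e_1,e_2$.

Suppose first that $e_2=xe_1$ for some $x\in\Gamma$. Since colors are preserved, $x$ fixes the common vertex. The fold replaces $\Gamma_{e_1}$ by $\langle\Gamma_{e_1},x\rangle$ and $\Gamma_{v_1}$ by $\langle\Gamma_{v_1},x\rangle$. Apply (7) with $E=\Gamma_{e_1}$, $A=\Gamma_{v_1}$ and $B=\langle E,x\rangle$. The group $B$ fixes $\pi(e_1)$, so its vertex weight equals $\omega(B)$, and $\Phi$ does not increase.

Suppose next that $e_1$ and $e_2$ lie in different orbits. First fold $e_1$ with its translates under generators of $\Gamma_{e_2}$, and vice versa. These are folds of the preceding kind, and they are consequences of the desired fold. We may thus assume $\Gamma_{e_1}=\Gamma_{e_2}=E$. The fold then removes one edge orbit of weight $\omega(E)$.

* If $v_1$ and $v_2$ lie in different orbits, they merge into a vertex with stabilizer $\langle\Gamma_{v_1},\Gamma_{v_2}\rangle$, and (7) applies.
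* If they lie in the same orbit, only the weight of that vertex orbit can change. It drops by at most $\omega(\Gamma_{v_1})\le\omega(E)$.

Hence $\Phi(T)\le4(r-1)$. In $T$, edges and white vertices have weight $1$, and black vertices have weight $0$ by (b). The graph $T/\Gamma$ is connected, so its number of edges is at least its number of vertices minus one. Thus $\Phi(T)\ge s-1$, and $s\le4r-3$. ∎

### 6.3. Proof of Theorem D

Let $B\ne M$ be a union of consecutive slabs in (5). Its components are admissible and have negative Euler characteristic, and $|\chi(B)|=\frac12|\chi(\partial B)|=O(r)$. If $B$ contains no rigid submanifold, Lemma 6.2 gives
$$m(B)\le22|\chi(B)|=O(r). \tag{8}$$

Group the slabs from left to right into blocks, ending a block as soon as it contains a rigid submanifold. The last block may contain none. Rigid submanifolds can be pushed into the interiors of their blocks, so by Lemma 6.3 there are at most $4r-2$ blocks.

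Removing the last slab from a block leaves either the empty set or a union to which (8) applies. By (6), each block therefore has $m=O(r)$. The blocks are glued along surfaces $F_i$ with $m(F_i)=O(r)$. Applying (6) once more gives
$$g(M)\le m(M)=O(r^2).$$

Finally, suppose $M$ has cusps. By Futer and Purcell [FP], it has a closed hyperbolic Dehn filling $M'$ in which every Heegaard surface of genus at most $g(M)$ is isotopic to a Heegaard surface of $M$. Then $g(M)\le g(M')$ and $\operatorname{rk}(M')\le\operatorname{rk}(M)$, so the closed case gives the result. ∎

## References

[AN] M. Abért, N. Nikolov, *Rank gradient, cost of groups and the rank versus Heegaard genus problem*, J. Eur. Math. Soc. 14 (2012).

[Ag1] I. Agol, *Tameness of hyperbolic 3-manifolds*, arXiv:math/0405568.

[Ag2] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).

[ABB] S. Alexander, I. D. Berg, R. Bishop, *Geometric curvature bounds in Riemannian manifolds with boundary*, Trans. Amer. Math. Soc. 339 (1993).

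[AKP] S. Alexander, V. Kapovitch, A. Petrunin, *Alexandrov Geometry: Foundations*, Amer. Math. Soc., 2024.

[BCW] D. Bachman, D. Cooper, M. White, *Large embedded balls and Heegaard genus in negative curvature*, Algebr. Geom. Topol. 4 (2004).

[BSe] D. Bienstock, P. Seymour, *Monotonicity in graph searching*, J. Algorithms 12 (1991).

[BS] I. Biringer, J. Souto, *Thick hyperbolic 3-manifolds with bounded rank*, arXiv:1708.01774.

[BuS] M. Burger, P. Sarnak, *Ramanujan duals II*, Invent. Math. 106 (1991).

[CG] D. Calegari, D. Gabai, *Shrinkwrapping and the taming of hyperbolic 3-manifolds*, J. Amer. Math. Soc. 19 (2006).

[Ca] R. Canary, *Ends of hyperbolic 3-manifolds*, J. Amer. Math. Soc. 6 (1993).

[DFV] J. DeBlois, S. Friedl, S. Vidussi, *Rank gradients of infinite cyclic covers of 3-manifolds*, Michigan Math. J. 63 (2014).

[DM] N. De Ponti, A. Mondino, *Sharp Cheeger–Buser type inequalities in RCD(K,∞) spaces*, J. Geom. Anal. 31 (2021).

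[DS] M. Donoso-Echenique, E. Silva, *The first ℓ²-Betti number, cost and rank gradient of few-relator random groups*, arXiv:2610.29502.

[FHS] M. Freedman, J. Hass, P. Scott, *Least area incompressible surfaces in 3-manifolds*, Invent. Math. 71 (1983).

[FP] D. Futer, J. Purcell, *Explicit Dehn filling and Heegaard splittings*, Comm. Anal. Geom. 21 (2013).

[Gi] D. Girão, *Rank gradient in co-final towers of certain Kleinian groups*, arXiv:1102.4281.

[He] J. Hempel, *3-Manifolds*, Ann. of Math. Studies 86, 1976.

[Hi] M. Hill, *Accessibility of partially acylindrical actions*, preprint.

[HM] D. Hoffoss, J. Maher, *Morse area and Scharlemann–Thompson width for hyperbolic 3-manifolds*, arXiv:1503.08521.

[JS] W. Jaco, P. Shalen, *Seifert fibered spaces in 3-manifolds*, Mem. Amer. Math. Soc. 220 (1979).

[KR] T. Kobayashi, Y. Rieck, *A linear bound on the tetrahedral number of manifolds of bounded volume (after Jørgensen and Thurston)*, Contemp. Math. 560 (2011); arXiv:1205.2441.

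[La] M. Lackenby, *Heegaard splittings, the virtually Haken conjecture and Property (τ)*, Invent. Math. 164 (2006).

[Li] T. Li, *Rank and genus of 3-manifolds*, J. Amer. Math. Soc. 26 (2013).

[LLR] D. Long, A. Lubotzky, A. Reid, *Heegaard genus and property τ for hyperbolic 3-manifolds*, J. Topol. 1 (2008).

[Lu] A. Lubotzky, *Discrete Groups, Expanding Graphs and Invariant Measures*, Birkhäuser, 1994.

[Ma] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge Univ. Press, 2012.

[Mc] D. McCullough, *Compact submanifolds of 3-manifolds with boundary*, Quart. J. Math. 37 (1986).

[OA] OpenAI, *A group without fixed price*, preprint, October 2026, github.com/openai/math.

[SV] A. Salehi Golsefidy, P. Varjú, *Expansion in perfect groups*, Geom. Funct. Anal. 22 (2012).

[ST] M. Scharlemann, A. Thompson, *Thin position for 3-manifolds*, Contemp. Math. 164 (1994).

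[So] T. Soma, *Existence of ruled wrappings in hyperbolic 3-manifolds*, Geom. Topol. 10 (2006).

[Wa] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).

[We] R. Weidmann, *On accessibility of finitely generated groups*, Quart. J. Math. 63 (2012).

[Ze] M. Zevenbergen, *Arithmetic hyperbolic manifolds with bounded rank*, arXiv:2610.18841.
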